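# Simple Loops and GL(n) Representations of Surface Groups

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

**1.1.** Let $\Sigma_{g,r}$ be the compact oriented surface of genus $g$ with $r$ boundary components. A representation of its fundamental group is *canonical* if its conjugacy class has a finite orbit under the mapping class group. A representation with finite image is canonical and has finite order on every loop. We prove converses to both statements for ranks up to a constant times $g/\log g$.

**Theorem.** *There is an absolute constant $C$ with the following property. Suppose $g\ge Cn\log 2n$, and let $\rho:\pi_1(\Sigma_{g,r})\to GL(n,\mathbf C)$ be any representation. Then $\rho$ has finite image if either*

*(a) $\rho$ has finite order on every non-separating simple loop, or*

*(b) $\rho$ is canonical.*

Landesman and Litt [LL] proved (b) for $n<\sqrt{g+1}$, which is the best earlier range known to us. The new range is optimal up to the logarithm. Indeed, the affine action of the group on $H_1(\Sigma_{g,0},\mathbf C)$ by translations is a canonical representation of rank $2g+1$ with infinite image. We have not optimized $C$, so [LL] remains stronger in small genus.

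**1.2.** Luo [Lu] showed that the $SL(2)$ characters of a surface group are governed by their values on simple loops, and asked what happens for $GL(n)$. Theorem 1.1 rests on the following result, which says that simple loops satisfy no polynomial equation of low degree.

**Theorem.** *There is an absolute constant $C$ with the following property. Suppose $r\le1$, $D\geq 1$ and $g\ge C(n+D)\log 2n$. Let $\rho:\pi_1(\Sigma_{g,r})\to GL(n,\mathbf C)$ be semisimple. If a polynomial of degree at most $D$ in the matrix entries vanishes at $\rho(x)$ for every non-separating simple based loop $x$, then it vanishes on the whole image of $\rho$.*

Take $D=1$ and the direct sum of two semisimplifications. After enlarging $C$ we obtain:

**Corollary.** *If $r\le 1$ and $g\ge Cn\log 2n$, a $GL(n,\mathbf C)$ character of $\pi_1(\Sigma_{g,r})$ is determined by its values on non-separating simple loops.*

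**1.3.** The Grothendieck–Katz conjecture predicts that an algebraic connection whose $p$-curvature vanishes for almost all primes $p$ has finite monodromy. A curve over a finitely generated subfield of $\mathbf C$ is *generic* if its classifying map dominates the moduli space. Shankar [Sh] proved that on a generic curve such a connection has monodromy of finite order along every simple loop. Theorem 1.1(a) therefore gives:

**Corollary.** *The Grothendieck–Katz conjecture holds for connections of rank $n$ on a generic curve of genus $g\ge Cn\log 2n$.*

**1.4.** Luo's question ([Lu], §9) was about existence. Suppose a function on a surface group restricts to a $GL(n,\mathbf C)$ character on every 1-holed torus and every 4-holed sphere. Does one global character agree with it on all these subsurfaces? Corollary 1.2 shows that the answer is no for each $n\ge14$, on closed surfaces of large genus.

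To see this, map the surface group onto $Q=(\mathbf Z/2)^4$. Let $R$ be the regular character of $Q$, let $\chi$ be a non-trivial linear character, and put $f=R+(n-14)\chi-2$. The subsurface groups have at most three generators, so they map to proper subgroups of $Q$. On a proper subgroup $R$ contains the trivial character at least twice, so $f$ is a character there.

If $\rho$ agreed with $f$ on simple loops, then $\rho\oplus1\oplus1$ would have character $R+(n-14)\chi$. This is impossible, because the latter contains the trivial character only once.

**1.5.** The rank two theory behind theorem 1.1 and corollary 1.3 is due to Patel, Shankar and Whang [PSW] and to Biswas, Gupta, Mj and Whang [BGMW]. Some restriction on the rank is necessary in theorem 1.1(a): Koberda and Santharoubane [KS] found representations with infinite image that have finite order on all simple loops. Bridgeman, Canary and Labourie [BCL] proved the conclusion of corollary 1.2 for Hitchin representations.

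The proof in [LL] uses non-abelian Hodge theory and the Langlands correspondence. Ours uses neither. It starts from the fact that a product of two suitably placed simple loops is again simple. We deduce that a point of a CAT(0) space can be made exponentially close to invariant by discarding handles (§4). Applied to subspaces, this forces the linear span of the simple loops to grow exponentially with the number of handles.

Several ingredients have earlier models:

- Proposition 4.2 is an analogue for simple loops of the theorems of Bergman–Lenstra [BL] and Wagner [Wa] on almost invariant subobjects.
- Growth by random subproducts goes back to Erdős and Rényi [ER].
- Trivial handles for finite quotients were used by Dunfield and Thurston [DT].
- The alternative between Frobenius and inertia in §6 is modelled on Amoroso–Dvornicich [AD].

**1.6.** Sections 2 and 3 collect the facts we need about matrices and surfaces. The contraction lemma is proved in §4 and theorem 1.2 in §5. In §6 we treat semisimple representations whose eigenvalues on simple loops are roots of unity. Theorem 1.1 is proved in §7, and §8 lists some questions. The symbols $C_1,C_2,\dots$ denote absolute constants.

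## §2. Preliminaries on Matrices

**2.1.** For subspaces $U,W$ of a finite dimensional vector space $M$, put
$$\operatorname{dist}(U,W)=\dim U+\dim W-2\dim(U\cap W).$$
This is a metric bounded by $\dim M$. For $x\in GL(M)$ we have $\operatorname{dist}(W,xW)=2(\dim(W+xW)-\dim W)$.

A basis of $M$ with real weights defines a *filtration*, whose step at $s$ is spanned by the basis vectors of weight at least $s$. Any two filtrations can be defined by the same basis. Their distance $d$ is the Euclidean distance between the two weight vectors.

The space of filtrations is the product of a line with the Euclidean cone on the spherical building of $M$. It is thus a complete CAT(0) space ([BH], II.10A.4 and II.3.14), and $GL(M)$ acts on it by isometries. We identify a subspace with the filtration having weight $1$ on it and weight $0$ on a complement. Then $d(U,W)^2=\operatorname{dist}(U,W)$.

A random point $\xi$ of a complete CAT(0) space, taking finitely many values, has a barycenter $b$. For every point $z$ it satisfies ([St], §4)
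$$\mathbf E\,d(\xi,z)^2\ge \mathbf E\,d(\xi,b)^2+d(b,z)^2. \tag{1}$$

**2.2.** Sharper forms of the next lemma were studied by Laffey [La] and Blumenthal–First [BF]. We prove the version we need.

**Lemma.** *Let $S$ be a finite set of endomorphisms of an $n$-dimensional space $V$ over an algebraically closed field. There is a subset of at most $4n$ elements of $S$ under which every $S$-composition factor of $V$ remains irreducible.*

*Proof.* For a unital algebra $B\subset \operatorname{End}V$, let $\ell(B)$ be the length of $V$, and let $\nu(B)$ be the number of isomorphism classes of composition factors. If $B\subset B'$ and $e=\ell(B)-\ell(B')$, then $\nu(B)\le \nu(B')+e$. Hence, on passing from $B$ to $B'$, the positive integer $2\ell-\nu$ drops by at least $e$. It drops by at least $1$ if the pair $(\ell,\nu)$ changes. If the pair does not change, the density theorem gives $B'=B+\operatorname{rad}B'$, and also $\operatorname{rad}B\subset\operatorname{rad}B'$.

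Start with the scalars, for which $2\ell-\nu=2n-1$. Repeatedly adjoin to the current algebra $B$ a minimal subset $S_1\subset S$ that changes $(\ell,\nu)$, obtaining $B'$. It suffices to show that $2\ell-\nu$ drops by at least $|S_1|/2$. This is clear if $|S_1|=1$, so assume $|S_1|\ge2$.

By minimality, each $s\in S_1$ is congruent modulo $B$ to some $r_s\in\operatorname{rad}\langle B,s\rangle$. Moreover $r_s\in\operatorname{rad}\langle B,S'\rangle$ for every proper subset $S'$ of $S_1$ containing $s$. Let $\mathfrak a$ be the ideal of $B'$ generated by the $r_s$. Since $B'=B+\mathfrak a$ and $(\ell,\nu)$ has changed, $\mathfrak a$ acts non-trivially on some $B'$-composition factor $V'$. Thus no power of $\mathfrak a$ kills $V'$.

Let $\ell'$ be the length of $V'$ over $B$, and suppose $\ell'<|S_1|$. A product of $\ell'$ elements $r_s$, with elements of $B$ between them, then lies in $(\operatorname{rad}\langle B,S'\rangle)^{\ell'}$ for a proper subset $S'$. So it kills $V'$, and therefore $\mathfrak a^{\ell'}V'=0$, a contradiction. Hence $e\ge\ell'-1\ge|S_1|-1\ge|S_1|/2$. $\square$

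**2.3.** We use the following known results.

(a) (Serre [Se]) In characteristic $p$, a tensor product of semisimple representations $V_i$ of a group is semisimple if $\sum(\dim V_i-1)<p$.

(b) (Jordan, Collins [Co]) A finite subgroup of $GL(n,\mathbf C)$ has an abelian normal subgroup of index at most $(2n)^{C_0n}$. For $n\ge71$ the index is at most $(n+1)!$. This bound depends on the classification of finite simple groups, and we use it only in lemma 5.6.

(c) (Burnside, Schur) A subgroup of $GL(n,\mathbf C)$ is finite if it is semisimple and has finitely many traces, or if it is a finitely generated torsion group.

## §3. Simple Loops on Surfaces and Random Markings

**3.1.** Let $Y\cong\Sigma_{g,1}$ be a rectangle with $2g$ bands attached along its top side, in $g$ consecutive linked pairs. We call the pairs *handles*. The bottom side $J$ serves as base point, and $F=\pi_1(Y,J)$.

An *arc* is an element of $F$ represented by a non-separating properly embedded arc with both ends on $J$, oriented from its left end to its right end. Closing an arc along $J$ gives a non-separating simple loop. The bands of the $i$-th handle carry arcs $a_i,b_i$, and these arcs freely generate $F$.

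For $I\subset\{1,\dots,g\}$, let $Y_I$ be the rectangle together with the handles in $I$, and let $F_I$ be its fundamental group. We use the subscripts $\le j$ and $>j$ for the two obvious intervals.

Let $\Lambda_j$ be the group of mapping classes of $Y$ supported to the right of a vertical segment separating the first $j$ handles from the others. It fixes $F_{\le j}$ pointwise and acts on $F_{>j}$ as the mapping class group of $Y_{>j}$. A *change of marking* replaces a homomorphism $\rho$ on $F$ by $\rho\circ\varphi$, with $\varphi\in\Lambda_0$.

We need three facts.

(a) *$\Lambda_j$ is transitive on the arcs of $Y_{>j}$.*

(b) *If $x$ is an arc of $Y_{\{j+1,\dots,i\}}$ and $y$ is an arc of $Y_{>i}$, then $xy$ is an arc of $Y_{>j}$.*

(c) *If $I,I'\subset\{j+1,\dots,g\}$ have the same size, some element of $\Lambda_j$ maps $F_I$ onto $F_{I'}$.*

For (a), cut along the arc and apply the classification of surfaces. For (c), shrink $Y_I$ until it meets $\partial Y$ only in $J$, and cut along its frontier. For (b), join the right end of $x$ to the left end of $y$ close to $J$. The result is embedded and homologically non-trivial.

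We regard $Y$ as a subsurface of $\Sigma_{g,r}$ and extend its mapping classes by the identity. The map $F\to\pi_1(\Sigma_{g,r})$ is onto when $r\le1$.

**3.2.** Let $\Sigma=\Sigma_{g,r}$, and let $\Gamma\subset\pi_1(\Sigma)$ be the subgroup carried by the complement of the first handle. Thus $\Gamma$, $a_1$ and $b_1$ generate $\pi_1(\Sigma)$.

**Lemma.** *Let $\rho$ be a homomorphism on $\pi_1(\Sigma)$ with $\rho(b_1)=1$, and let $\gamma\in\rho(\Gamma)$. There is a mapping class $\varphi$ fixing the base point such that $\rho\varphi$ agrees with $\rho$ on $\Gamma$ and on $b_1$, while $\rho\varphi(a_1)=\rho(a_1)\gamma$.*

*Proof.* Cut $\Sigma$ along the simple closed curve determined by $b_1$, and cap off with two discs to get $\Sigma'$. The quotient of $\pi_1(\Sigma)$ by the normal closure of $b_1$ is $\langle a_1\rangle*\pi_1(\Sigma')$, and $\Gamma$ maps onto the second factor.

Pushing one of the discs around a loop of $\Sigma'$ gives a homeomorphism of $\Sigma$. On the quotient it fixes $\pi_1(\Sigma')$ and multiplies $a_1$ on the right by an element of $\pi_1(\Sigma')$. Every element occurs for a suitable loop. $\square$

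**3.3.** Let $G$ be a finite group and let $\rho_0:F\to G$ be a homomorphism. A *random marking* is a uniformly distributed element $\rho$ of the finite orbit $\Omega=\{\rho_0\circ\varphi:\varphi\in\Lambda_0\}$.

Let $\mathcal F_j$ be the algebra of $\Lambda_j$-invariant subsets of $\Omega$. These algebras increase with $j$, and $\rho|F_{\le j}$ is $\mathcal F_j$-measurable. Conditionally on $\mathcal F_j$, the restriction $\rho|F_{>j}$ is a random marking of $Y_{>j}$. By 3.1(c), the distribution of the subgroup $\rho(F_I)$ depends only on $|I|$.

**3.4.** Given an event $\mathcal E\subset\Omega$, call the time $j$ *safe* if $\mathbf P(\mathcal E\mid\mathcal F_j)\ge\frac12$. Put $c=10^{-4}$.

**Lemma.** *For $1\le j\le h$, let $\psi_j$ be $\mathcal F_j$-measurable with values in $\{0\}\cup[1/L,L]$. Suppose $\mathbf E(\psi_{j+1}\mid\mathcal F_j)\le(1-c)\psi_j$ at every safe time $j<h$. Then*
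$$\mathbf P(\psi_h\ne0)\le 2(1-\mathbf P(\mathcal E))+L^2(1-c)^{h-1}.$$

*Proof.* By Doob's maximal inequality, the probability that some time is unsafe is at most $2(1-\mathbf P(\mathcal E))$. Multiply $\psi_j$ by the indicator of the event that all earlier times are safe. By induction this product has expectation at most $L(1-c)^{j-1}$. Markov's inequality finishes the proof. $\square$

## §4. The Contraction Lemma

**4.1.** Let $G$ act by isometries on a complete CAT(0) space $X$, and write $\|\cdot\|$ for the $L^2$ norm on $\Omega$. For an $\mathcal F_j$-measurable map $p:\Omega\to X$ with $j<g$, put
$$\delta(p)=\|d(p,\rho(x)p)\|,$$
where $x$ is an arc of $Y_{>j}$. By 3.1(a) this does not depend on $x$. In particular it does not change when $j$ is increased.

**Lemma.** *If $p$ is $\mathcal F_j$-measurable and $j+16<g$, there is an $\mathcal F_{j+16}$-measurable map $q$ with $\|d(p,q)\|\le\delta(p)$ and $\delta(q)\le\delta(p)/2$.*

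*Proof.* For $j\le i\le j+16$, take an arc $x$ of $Y_{>i}$. Let $q_i$ be the barycenter of the conditional distribution of $\rho(x)p$ given $\mathcal F_i$, and put $v_i=\|d(\rho(x)p,q_i)\|^2$. By 3.1(a), neither depends on $x$. By (1), every $\mathcal F_i$-measurable $z$ satisfies
$$\|d(\rho(x)p,z)\|^2\ge v_i+\|d(q_i,z)\|^2. \tag{2}$$
Taking $z=p$ gives $v_i\le\delta(p)^2$ and $\|d(p,q_i)\|\le\delta(p)$.

Now let $i<j+16$, put $a=a_{i+1}$, and let $y$ be an arc of $Y_{>i+1}$. By 3.1(b), both $y$ and $ay$ are arcs of $Y_{>i}$. Hence
$$v_i=\|d(\rho(y)p,q_i)\|^2=\|d(\rho(y)p,\rho(a)^{-1}q_i)\|^2.$$
Both $q_i$ and $\rho(a)^{-1}q_i$ are $\mathcal F_{i+1}$-measurable. By (2) with $i+1$ in place of $i$, we have $v_i\ge v_{i+1}$, and each of these two maps is within $L^2$ distance $\sqrt{v_i-v_{i+1}}$ of $q_{i+1}$. Therefore
$$\delta(q_i)\le2\sqrt{v_i-v_{i+1}}.$$
The sixteen differences $v_i-v_{i+1}$ have sum at most $\delta(p)^2$. Choose $i$ for which the difference is at most $\delta(p)^2/16$, and take $q=q_i$. $\square$

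**4.2.** We apply the lemma to the space of filtrations.

**Proposition.** *Let $M$ be a $G$-module of dimension at most $N$, over any field. Suppose $k\ge C_1\log(2gN)$ and $j+k<g$. Let $I\subset\{j+1,\dots,g\}$ have $g-j-k$ elements. Let $W$ be an $\mathcal F_j$-measurable subspace of $M$, and put*
$$\Delta=\mathbf E\big(\operatorname{dist}(W,\rho(a_{j+1})W)\mid\mathcal F_j\big).$$
*Conditionally on $\mathcal F_j$, with probability at least $9/10$ there is a $\rho(F_I)$-invariant subspace $W'$ with $\operatorname{dist}(W,W')\le720\Delta$.*

*Proof.* Work on one atom of $\mathcal F_j$. By 3.3 and 3.1(c), we may assume that $j=0$, that $W$ is constant, and that $I=\{k+1,\dots,g\}$. Regarded as a filtration, $W$ has $\delta(W)^2=\Delta\le N$.

Apply lemma 4.1 successively $t=\lfloor k/16\rfloor$ times. This gives an $\mathcal F_k$-measurable filtration $q$ with
$$\|d(W,q)\|^2\le4\Delta,\qquad \delta(q)^2\le4^{-t}N.$$
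Since $q$ has at most $N$ weights, some open subinterval of $[\frac13,\frac23]$ of length $\eta=1/(3N+3)$ contains none of them. Let $W'$ be the step of $q$ at the midpoint of such an interval.

In a basis adapted to $W$ and $q$, a basis vector lying in exactly one of $W$ and $W'$ has its two weights at least $\frac13$ apart. Thus $\operatorname{dist}(W,W')\le9\,d(W,q)^2$. By Markov's inequality, this exceeds $720\Delta$ with probability at most $1/20$.

In the same way, $\rho(x)W'\ne W'$ implies $d(q,\rho(x)q)\ge\eta$. The group $F_{>k}$ is generated by at most $2g$ arcs of $Y_{>k}$. So it fails to preserve $W'$ with probability at most $2g\,\eta^{-2}4^{-t}N$. This is at most $1/20$ when $C_1$ is large. $\square$

Since the proof works on one atom at a time, the module $M$ may depend on the atom. The proposition also applies to right modules, by letting $G$ act through inverses.

## §5. The Proof of Theorem 1.2

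**5.1.** We use twice the following inequality. If $u,v>0$ and $0\le t\le\min(u,v)$, then
$$\frac{v-t}{u+t}\le\frac vu\Big(1-\frac{t}{2\min(u,v)}\Big). \tag{3}$$

**5.2.** The first step is to show that a random subsurface is usually irreducible.

**Proposition.** *Let $\rho_0:F\to G$ be onto. Let $V_1,\dots,V_s$ be irreducible $G$-modules over an algebraically closed field, of total dimension $n$. If $g\ge C_2n\log2n$ and $m=\lfloor g/10\rfloor$, then with probability at least $0.99$ all the $V_i$ are irreducible under $\rho(F_{\le m})$.*

*Proof.* Let $h$ be a sufficiently large absolute multiple of $\log(2gn)$. We use proposition 4.2 with $k=h$. If $C_2$ is large, then $h\le m$ and $8nh/g\le1/400$.

Let $\mathcal E$ be the event that all the $V_i$ are irreducible under $\rho(F_{>2h})$. By lemma 2.2, for each $\rho\in\Omega$ some set of at most $4n$ handles acts irreducibly on all the $V_i$. A uniformly chosen set of $g-2h$ handles contains this set with probability at least $1-8nh/g$. By 3.3, it follows that $\mathbf P(\mathcal E)\ge1-1/400$.

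Fix $i$, and let $B_j\subset\operatorname{End}V_i$ be the algebra generated by $\rho(F_{\le j})$. Let $u$ and $v$ be its dimension and codimension. Suppose that $j<h$ is safe and that $v>0$. Put
$$t=\min(u,\ \dim B_{j+1}-u)\le\min(u,v),\qquad \bar t=\mathbf E(t\mid\mathcal F_j).$$
Multiplication by $\rho(a_{j+1})$, on either side, moves $B_j$ a distance at most $2t$.

Apply proposition 4.2 to left and to right multiplication, with $I=\{j+h+1,\dots,g\}$. With positive conditional probability, both conclusions and the event $\mathcal E$ hold together. Hence $\operatorname{End}V_i$ has a left ideal $L$ and a right ideal $R$, each within distance $1440\,\bar t$ of $B_j$.

Write $n_i=\dim V_i$, $\dim L=n_i\alpha$ and $\dim R=n_i\beta$. Then $\dim(L\cap R)=\alpha\beta$, so
$$\operatorname{dist}(L,R)=\alpha(n_i-\beta)+\beta(n_i-\alpha)\ge\min(\dim L,\operatorname{codim}L).$$
Consequently
$$\min(u,v)\le\operatorname{dist}(B_j,L)+\operatorname{dist}(L,R)\le4320\,\bar t.$$
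By (3), the ratio $v/u$ shrinks in conditional expectation by a factor of at least $1-c$.

Let $\psi_j$ be the sum of these ratios over $i$. Lemma 3.4 gives
$$\mathbf P(\psi_h\ne0)\le\tfrac1{200}+n^4(1-c)^{h-1}\le0.01.\qquad\square$$

**5.3.** Let $M$ be a $G$-module of dimension $N$, and let $A\subset\operatorname{End}M$ be the linear span of the image of $G$. Call a subgroup of $G$ *good* if every subgroup containing it acts semisimply on both $M$ and $\operatorname{End}M$.

**Proposition.** *Let $\rho_0:F\to G$ be onto, let $g\ge C_3\log2N$, and put $m=\lfloor g/10\rfloor$. Suppose that $\rho(F_{\le m})$ is good with probability at least $0.99$. Then the images of the arcs under $\rho_0$ span $A$.*

*Proof.* Take $C_3$ so large that proposition 4.2 applies with $k=m$ to modules of dimension $2N^2$, and that $N^4(1-c)^{m-1}\le0.01$.

*Step 1. With probability at least $0.96$, the group $\rho(F_{\le m})$ spans $A$.*

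Let $Z_j$ and $Z$ be the centralizers in $\operatorname{End}M$ of $\rho(F_{\le j})$ and of $G$. Put $\psi_j=\dim Z_j-\dim Z$. Let $\mathcal E$ be the event that $\rho(F_{>g-m})$ is good, and let $j<m$ be safe.

Consider the module $\operatorname{End}M\oplus Z_j$, where $G$ acts by conjugation on the first summand and trivially on the second. Let $W$ be the diagonal copy of $Z_j$. Then
$$\operatorname{dist}(W,\rho(a_{j+1})W)\le2(\psi_j-\psi_{j+1}).$$
Put $e=1440\,\mathbf E(\psi_j-\psi_{j+1}\mid\mathcal F_j)$. Apply proposition 4.2 to each of the sets
$$I_1=\{j+m+1,\dots,g\},\qquad I_2=\{j+1,\dots,j+m\}\cup\{j+2m+1,\dots,g\}.$$
Both contain the last $m$ handles. So for some $\rho$ in the given atom of $\mathcal F_j$, each group $\rho(F_{I_\kappa})$, $\kappa=1,2$, acts semisimply and preserves a subspace $U$ with $\operatorname{dist}(W,U)\le e$.

Write $U=U_0\oplus U_1$, where $U_0$ consists of the fixed vectors and $U_1$ has no trivial constituent. The projection to the second summand kills $U_1$ and is injective on $W$. Hence $\dim U_1\le\dim U-\dim(W\cap U)$. It follows that $W\cap U_0$ has codimension at most $\operatorname{dist}(W,U)\le e$ in $W$.

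In other words, $\rho(F_{I_\kappa})$ centralizes a subspace of $Z_j$ of codimension at most $e$. The first $j$ handles, together with $I_1$ and $I_2$, make up all the handles. Therefore $\psi_j\le2e$, which gives $\mathbf E(\psi_{j+1}\mid\mathcal F_j)\le(1-c)\psi_j$.

By lemma 3.4, $Z_m=Z$ with probability at least $0.97$. If moreover $\rho(F_{\le m})$ is good, it spans $A$ by the double centralizer theorem.

*Step 2.* Suppose that a non-zero linear functional $\lambda$ on $A$ vanishes on the images of all arcs. Form the right $A$-module
$$M'=A/\{a\in A:\lambda(aA)=0\}.$$
The functional $\lambda$ descends to $M'$, and no non-zero submodule of $M'$ lies in its kernel.

Let $W_1\subset M'$ be the line spanned by the class of $\rho(a_1)$, and put
$$W_{j+1}=W_j+W_j\,\rho(a_{j+1}).$$
By 3.1(b), each $W_j$ is spanned by images of arcs, so $W_j\subset\ker\lambda$.

Among the submodules $P$ that meet $W_j$ non-trivially, choose one minimizing $v/u$, where $u=\dim(W_j\cap P)$ and $v=\dim P-u$. Let $\psi_j$ be this minimum. It is never zero, since $P\not\subset\ker\lambda$.

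Put $W=W_j\cap P$. We claim that every submodule $P'$ satisfies
$$\operatorname{dist}(W,P')\ge\tfrac12\min(u,v). \tag{4}$$
Otherwise $W\cap P'$ would have dimension greater than $u/2$ and codimension less than $v/2$ in $P'$. This would contradict the choice of $P$.

Let $\mathcal E$ now be the event that $\rho(F_{>g-m})$ spans $A$. By step 1 and 3.3, it has probability at least $0.96$. Let $j<m$ be safe, and put
$$t=\dim(W+W\rho(a_{j+1}))-u\le\min(u,v).$$
Proposition 4.2, applied with the set $I_1$, gives a submodule within distance $1440\,\mathbf E(t\mid\mathcal F_j)$ of $W$. By (4), $\mathbf E(t\mid\mathcal F_j)\ge\min(u,v)/2880$.

Since $W+W\rho(a_{j+1})\subset W_{j+1}\cap P$, we have $\psi_{j+1}\le(v-t)/(u+t)$. So (3) and lemma 3.4 give $\mathbf P(\psi_m\ne0)\le0.09$. This contradicts the fact that $\psi_m$ is never zero. $\square$

**5.4.** We now prove theorem 1.2 in the following form. *If $\rho:F\to GL(n,\mathbf C)$ is semisimple and $g\ge C(n+D)\log 2n$, then a polynomial $f$ of degree at most $D$ that vanishes on the images of all arcs vanishes on $\rho(F)$.*

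Suppose that $f(\rho(w))\ne0$ for some $w\in F$. Write $\rho$ in block diagonal form with irreducible blocks. Choose a finitely generated subring of $\mathbf C$ that contains the entries of $\rho(F)$ and the coefficients of $f$, and in which the following are units:

- the numbers $f(\rho(w))$ and $(2Dn)!$;
- for each block, the determinant of a basis of its full matrix algebra chosen from the image of $F$.

Reduce modulo a maximal ideal and extend scalars to the algebraic closure of the finite residue field. We obtain a representation $V$ with finite image $G$ and irreducible blocks, in characteristic greater than $2Dn$. The reduction of $f$ vanishes on the arcs but not on $G$.

Put $M=\bigoplus_{i=0}^DV^{\otimes i}$, so that $\log(2\dim M)\le(D+1)\log2n$. By 2.3(a), any subgroup that is irreducible on all blocks of $V$ is good. So proposition 5.2 supplies the hypothesis of proposition 5.3, and the arcs span $A$.

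But $f$ defines a non-zero linear functional on $A$ that vanishes on the arcs. This is a contradiction. $\square$

**5.5.** Proposition 5.3 also applies to the regular representation over $\mathbf Q$, for which every subgroup is good.

**Corollary.** *If $F$ maps onto a finite group $G$ and $g\ge C_3\log2|G|$, then every element of $G$ is the image of an arc.*

The logarithmic order is sharp, since no arc is trivial in $H_1(Y,\mathbf Z/2)$.

**5.6.** We use the corollary to find handles on which a finite linear representation is trivial.

**Lemma.** *Suppose $\rho:F\to GL(n,\mathbf C)$ has finite image and $g\ge s+C_4n\log2n$. After a change of marking, $\rho$ is trivial on $F_{\le s}$.*

*Proof.* Let $Q$ be the quotient of $\rho(F)$ by the abelian normal subgroup given by 2.3(b). We treat the handles from left to right.

At stage $j$, corollary 5.5 gives an arc of $Y_{>j}$ that is trivial in $Q$. By 3.1(a) we may take it to be $b_{j+1}$. It may be that $F_{>j+1}$ has a smaller image in $Q$ than $F_{>j}$, but this happens at most $\log_2|Q|$ times. At every other stage, lemma 3.2 applied to $Y_{>j}$ makes $a_{j+1}$ trivial in $Q$ as well.

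After at most $s+n+\log_2|Q|$ stages, $s+n$ handles are trivial in $Q$. If $C_4$ is large, enough handles remain for corollary 5.5 to apply at every stage.

On the subsurface formed by these $s+n$ handles, $\rho$ is a sum of $n$ characters of finite order. Each character factors through a homomorphism from first homology to $\mathbf Z$. The mapping class group maps onto the integral symplectic group, which is transitive on primitive covectors.

We can therefore make the first homomorphism vanish on all handles but the first. Working in the remaining handles, we make the second vanish on all but the first two, and so on. This leaves $s$ handles on which $\rho$ is trivial. Now apply 3.1(c). $\square$

## §6. Roots of Unity as Eigenvalues of Simple Loops

**6.1.** Call a matrix *quasi-unipotent* if all its eigenvalues are roots of unity.

**Proposition.** *Suppose $g\ge C_5n\log2n$. A semisimple representation $\rho:F\to GL(n,\mathbf C)$ that is quasi-unipotent on every arc has finite image.*

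The proof occupies the rest of this section. Assume that the image is infinite, and choose a prime $p$ with $n+1<p\le2n+2$. We take $C_5$ large enough for 5.4 to apply in rank at most $2n$ and degree $p$.

**6.2.** We first simplify the representation. Let $H$ be the identity component of the Zariski closure of $\rho(F)$, and put $F_0=\rho^{-1}(H)$. Choose a non-trivial irreducible $H$-constituent $U_0$ of $\mathbf C^n$, and let $u$ be its dimension.

Let $F_1\subset F$ be the stabilizer of the isomorphism class of $U_0$, and let $d$ be its index. Then $du\le n$. We define a representation $U$ of $F_1$ as follows.

Suppose $u=1$. Then $U_0(F_0)$ is an infinite finitely generated abelian group. Compose $U_0$ with a non-zero map from this group to $\mathbf Z$. The result is invariant under conjugation by $F_1$, so by the transfer a non-zero multiple of it extends to a homomorphism $\theta:F_1\to\mathbf Z$. Put $U=2^{\theta}$. Then $U(y)=1$ whenever $\rho(y)$ is quasi-unipotent.

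Suppose $u>1$. By Schur's lemma, $U_0$ extends to a projective representation of $F_1$. Since $F_1$ is free, this lifts to $U:F_1\to SL(u,\mathbf C)$. Since $H$ is connected, $U$ is irreducible on every subgroup of finite index. Also $U(y)$ is quasi-unipotent whenever $\rho(y)$ is.

In either case, let $\tau$ be the representation of $F$ induced from $U$. It is semisimple, has rank at most $n$, and has infinite image.

If $x$ is an arc and $\zeta$ is an eigenvalue of $\tau(x)$, then for some $l\le d$ the number $\zeta^l$ is an eigenvalue of $U(y)$, where $y\in F_1$ is a conjugate of $x^l$. Thus $\zeta$ is a root of unity. These roots of unity have degree at most $n$ over a finitely generated field, so there are only finitely many. Let $m$ be the least common multiple of their orders.

**6.3. Lemma.** *The prime $p$ does not divide $m$.*

*Proof.* If $u=1$, all the orders are at most $d<p$. So let $u>1$, and suppose that $p^e$ exactly divides $m$, with $e\ge1$.

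At least $p-1$ classes $k\in(\mathbf Z/m)^*$ satisfy $k\equiv1 \pmod{m/p}$. For each of them, choose an automorphism $\sigma_k$ of $\mathbf C$ that raises the $m$-th roots of unity to the $k$-th power. Then
$$\operatorname{tr}\big(\sigma_k\tau(x)^p\big)=\operatorname{tr}\big(\tau(x)^p\big)$$
for every arc $x$. By 5.4, applied to $\sigma_k\tau\oplus\tau$, this identity holds for all $x\in F$.

Choose a normal subgroup $F_2\subset F_0$ of finite index in $F$ whose image under $\tau\oplus\bigoplus_k\sigma_k\tau$ has connected Zariski closure. The $p$-th power map of a connected complex algebraic group is dominant. Hence $\sigma_k\tau$ and $\tau$ have the same character on $F_2$.

It follows that each $\sigma_kU|F_2$ is one of the $d$ irreducible constituents of $\tau|F_2$. Since $p-1>du$, there is a set $\mathcal K$ of more than $u$ classes $k$ for which the $\sigma_kU$ are mutually isomorphic on $F_2$. By Schur's lemma they differ on $F_1$ by characters. These characters take values in the $u$-th roots of unity, because all the determinants are $1$.

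Thus, for each $y\in F_1$, the set of $u$-th powers of the eigenvalues of $\sigma_kU(y)$ is the same for all $k\in\mathcal K$. This set has at most $u$ elements.

Choose an arc with an eigenvalue $\zeta$ whose order is divisible by $p^e$, and take $l$ and $y$ as in 6.2. The set just described contains $\zeta^{luk}$ for all $k\in\mathcal K$. These numbers are distinct, since $p$ does not divide $lu$. This contradicts $|\mathcal K|>u$. $\square$

**6.4.** By lemma 6.3, some automorphism $\sigma$ of $\mathbf C$ raises the $m$-th roots of unity to the $p$-th power. Let $s$ be the order of $p$ modulo $m$. For every arc $x$,
$$\sigma(\operatorname{tr}\tau(x))=\operatorname{tr}\tau(x^p),\qquad \sigma^s(\operatorname{tr}\tau(x))=\operatorname{tr}\tau(x).$$
By 5.4, both identities hold for all $x\in F$. Iterating the first and then using the second gives $\operatorname{tr}\tau(x^{p^s})=\operatorname{tr}\tau(x)$ for all $x\in F$.

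Apply this to all powers of $x$. The map $\zeta\mapsto\zeta^{p^s}$ then permutes the eigenvalues of $\tau(x)$, so each of them has order dividing $p^{s\cdot n!}-1$.

Hence $\tau$ has finitely many traces, and its image is finite by 2.3(c). This contradicts 6.2 and proves proposition 6.1. $\square$

## §7. The Proof of Theorem 1.1

**7.1.** Suppose that $\rho$ has finite order on every non-separating simple loop of $\Sigma=\Sigma_{g,r}$. By proposition 6.1, the semisimplification of $\rho|F$ has finite image. By lemma 5.6, we may choose the marking so that $\rho(a_1)$ and $\rho(b_1)$ are unipotent. Since they have finite order, both are the identity.

Then $\rho(\Gamma)$ is the whole image of $\rho$. By lemma 3.2, each element of the image is the value of $\rho$ on a non-separating simple loop $\varphi(a_1)$. So the image is a finitely generated torsion group, and it is finite by 2.3(c). This proves part (a).

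**7.2.** For part (b) we need a fact about unipotent representations.

**Lemma.** *A canonical representation $\rho$ of $\pi_1(\Sigma_{n,1})$ by unipotent $n\times n$ matrices is trivial.*

*Proof.* Let $V_1\subset\mathbf C^n$ be the fixed space, and let $V_2$ be the fixed space of $\mathbf C^n/V_1$. If $\rho$ is non-trivial, the map $x\mapsto\rho(x)-1$ induces a non-zero linear map
$$\theta:H_1(\Sigma_{n,1},\mathbf C)\to\operatorname{Hom}(V_2,V_1).$$
Consider the algebraic group of triples $(\gamma,\alpha,\beta)\in Sp(2n,\mathbf C)\times GL(V_1)\times GL(V_2)$ such that $\theta(\gamma h)=\alpha\,\theta(h)\beta^{-1}$ for all $h$.

Since $\rho$ is canonical, the first projection of this group contains a subgroup of finite index in $Sp(2n,\mathbf Z)$. So the projection is onto. By Levi's theorem, $\mathfrak{sp}(2n,\mathbf C)$ then acts on $V_1$ and $V_2$ in such a way that $\theta$ is equivariant.

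Both spaces have dimension less than $2n$, so these actions are trivial. This forces $\theta=0$, a contradiction. $\square$

**7.3.** Now suppose that $\rho$ is canonical. Its restrictions to the subsurfaces $Y_I$ are canonical, and so are their composition factors. By lemma 2.2 and 3.1(c), we may assume that every composition factor $\rho_i$ of $\rho|F$ is irreducible on $F_{\le4n}$.

Let $x$ be an arc of $Y_{>4n}$, and let $T$ be the Dehn twist about the corresponding simple loop. Some positive power $T^s$ carries $\rho_i$ to a conjugate representation. Since $T$ fixes $F_{\le4n}$ pointwise, the conjugating matrix is scalar. Hence $\rho_i\circ T^s=\rho_i$. Evaluating on an arc dual to $x$ gives $\rho_i(x)^s=1$.

Proposition 6.1 now shows that the semisimplification of $\rho|F_{>4n}$ has finite image. By lemma 5.6, there is a subsurface of genus $n$ on which $\rho$ is unipotent. By lemma 7.2, $\rho$ is trivial on that subsurface. So after a change of marking we have $\rho(a_1)=\rho(b_1)=1$.

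For each $\gamma$ in the image of $\rho$, lemma 3.2 provides a representation $\rho_\gamma$ in the mapping class group orbit of $\rho$. It agrees with $\rho$ on $\Gamma$ and sends $a_1$ to $\gamma$.

A matrix conjugating $\rho_\gamma$ to $\rho_{\gamma'}$ centralizes $\rho(\Gamma)$, which is the whole image. Hence $\gamma=\gamma'$. Since the orbit contains only finitely many conjugacy classes, the image is finite. This proves part (b). $\square$

## §8. Some Questions

We do not know whether the logarithm can be removed from theorem 1.1. If it can, the least rank of a canonical representation of a closed surface group with infinite image grows exactly linearly with the genus.

For semisimple representations one may hope for much more. Proposition 5.3 needs only a genus proportional to the logarithm of the dimension. In corollary 1.2, the stronger hypothesis enters only through the use of lemma 2.2 in proposition 5.2. Is there a constant $\kappa>1$ such that simple loops determine all characters of rank at most $\kappa^g$? Does theorem 1.1 hold in that range for semisimple representations?

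Finally, 1.4 leaves Luo's existence question open in ranks $3$ to $13$. It is also open for functions that restrict to an irreducible character on some 3-holed sphere.
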